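# Hypertranscendence for linear difference equations over an arbitrary rational map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a rational map of degree at least 2 fixing 0. We determine all differentially algebraic Puiseux series that satisfy a linear equation $\sum a_i(z)f(R^{\circ i}(z))=b(z)$ of any order with algebraic coefficients. They are algebraic unless $R$ is a power, Chebyshev or Lattès map and 0 is repelling. In that case they form an explicit ring. The proof rests on the projective isomonodromy of Mitschi and Singer.

## 1. Introduction

Let $R\in\mathbb C(z)$ have degree $d\ge2$, with $R(0)=0$. Let $\mathcal P=\bigcup_n\mathbb C((z^{1/n}))$, and let $k\subset\mathcal P$ be the algebraic closure of $\mathbb C(z)$. The substitution $\sigma f=f\circ R$ is a continuous automorphism of $\mathcal P$ with $\sigma k=k$. (To define it on fractional powers, fix a logarithm of the first nonzero Taylor coefficient of $R$.) It satisfies $(\sigma f)'=R'\sigma(f')$. We study the equations

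$$a_0f+a_1\sigma f+\dots+a_n\sigma^nf=b,\qquad a_i,b\in k,\quad a_n\ne0. \tag{1}$$

Their solutions are the *$\sigma$-finite* series, that is, those lying in a finite-dimensional $\sigma$-stable $k$-subspace. These form a ring $\mathcal A\subset\mathcal P$ closed under differentiation. Put $\mathcal M=\operatorname{Frac}\mathcal A$. Let $\mathcal D\subset\mathcal P$ be the field of series that satisfy an algebraic differential equation over $\mathbb C(z)$. The other series are called *hypertranscendental*.

### Previous results

* Adamczewski, Dreyfus and Hardouin [ADH] treated equations of every order for shifts, for $z\mapsto qz$ and for $z\mapsto z^d$, with (ramified) rational coefficients. Series solutions are then (ramified) rational or hypertranscendental. Their work builds on [SS, DHR, AS].
* De Shalit, Hardouin and Roques [SHR] treated multiplication by an integer on an elliptic curve, with elliptic coefficients.
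* For general $R$, the known results concern order one. Schröder's, Böttcher's and Abel's equations are treated in [Ri, BB, DF]. Di Vizio, Fernandes and Mishna [DFM] treated $\sigma f=af+b$ with $a,b\in\mathbb C(z)$, when $R'(0)$ is zero or a root of unity. They showed that a solution in $\mathcal D$ satisfies some equation $f'=\alpha f+\beta$ over $\mathbb C(z)$, and that it is algebraic if $a=1$ or $b=0$.

The authors of [DFM] ask whether such a solution is always algebraic. They also leave the other values of $R'(0)$ open.

### New results

Call $R$ *integrable* if it is Möbius conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Lattès map. Such a map is a quotient of an affine map of a cylinder or a torus. If $R$ is integrable and $|R'(0)|>1$, let $u\in\mathcal P$ be the flat coordinate centred above 0 (see §2), and put

$$T=\begin{cases}k[u^r:r\in\mathbb Q]&\text{for power and Chebyshev maps,}\\ k[u^r:r\in\mathbb Q][\zeta(u)]&\text{for Lattès maps.}\end{cases}$$

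Here $\zeta$ is the Weierstrass zeta function of the torus. For example, $R=2z+z^2$ gives $u=\log(1+z)$. **In every other case put $T=k$.**

**Theorem 1.** *We have $\mathcal A\cap\mathcal D=T$ and $\mathcal M\cap\mathcal D=\operatorname{Frac}T$. The fields $\mathcal M$ and $\mathcal D$ are linearly disjoint over $\operatorname{Frac}T$.*

**Corollary 2.** *Suppose that $R$ is not integrable, or that $|R'(0)|\le1$. Then every solution of (1), and every rational expression in solutions of such equations, is algebraic or hypertranscendental. Solutions that are algebraically independent over $\mathbb C(z)$ remain so over $\mathcal D$.*

**Corollary 3.** *Suppose that $d\ge4$ and that $R$ has $2d-2$ distinct critical values. If (1) has coefficients in $\mathbb C(z)$ and $a_0\neq0$, then each solution in $\mathcal P$ is rational or hypertranscendental.*

This settles both questions of [DFM], in every order. Even for $R=z^d$, the algebraic coefficients, the statement on $\mathcal M$ and the linear disjointness go beyond the theorem of [ADH].

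### Method

Mitschi and Singer [MS] showed that, under an irreducibility hypothesis, a parameterized Galois group with constant derived group is constant up to scalars. They split the scalars off as a rank-one equation. This idea was carried to difference equations in [DHR, AS].

For general $R$, no nonzero derivation of $k$ over $\mathbb C$ commutes with $\sigma$, so there is no parameterized group over $k$. In §4 we apply the idea directly to the commutators of a derivation with the ordinary Galois Lie algebra. The obstruction to isomonodromy acts by scalars on all irreducible representations, and a rank-one computation removes it. The resulting isomonodromic modules are classified in §3.

## 2. Preliminaries

**Lemma 4.** *(a) $\mathcal P^\sigma=\mathbb C$. (b) If $h\in k\setminus\mathbb C$, then $\mathbb C(\sigma h)\ne\mathbb C(h)$.*

*Proof.* (a) From a nonconstant invariant we get one of positive valuation. Some rational power $t$ of it has valuation 1, and $z\in\mathbb C((t^{1/n}))$ for some $n$. A power of $\sigma$ fixes $t^{1/n}$, hence fixes $z$. This contradicts $d\geq2$.

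(b) For nonconstant $g,h\in k$ put $i(g,h)=[L:\mathbb C(h)]/[L:\mathbb C(g)]$, where $L$ is any finite extension of $\mathbb C(g,h)$. This index is multiplicative and $\sigma$-invariant. So $i(h,\sigma h)=i(h,z)\,i(z,\sigma z)\,i(\sigma z,\sigma h)=d\neq1$. ∎

We use the following classical facts [Mi, §§2–4]. The map $R$ is integrable if and only if $R\circ\Theta=\Theta\circ\varphi$, where $\Theta$ is a nonconstant rational function on $Y$, the curve $Y$ is $\mathbb G_m$ or elliptic, and $\varphi:Y\to Y$ is affine. One can then choose $\Theta$ to be the quotient by a finite group of automorphisms of the curve $Y$. Integrability is equivalent to the Thurston orbifold being Euclidean, so it holds for $R$ if and only if it holds for an iterate.

Suppose $R$ is integrable. Embed $K_0=\mathbb C(Y)$ in $k$ by $\Theta\mapsto z$. Since $\Theta$ is Galois, we may compose $\varphi$ with a deck transformation so that $\sigma|_{K_0}=\varphi^*$. An invariant differential $\omega\neq0$ on $Y$ satisfies $\sigma\omega=\lambda\omega$ with $|\lambda|>1$. The valuation of $\mathcal P$ determines a fixed point $y_0$ of $\varphi$ on the completion of $Y$. There are two cases.

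* If $y_0\in Y$, then 0 is repelling. Put $u=\int_{y_0}\omega\in\mathcal P$.
* If $y_0\notin Y$, then $Y=\mathbb G_m$ and $R$ has local degree $d$ at 0. Let $u$ be an indeterminate over $\mathcal P$.

In both cases $du=\omega$ and $\sigma u=\lambda u$; in the second case these are definitions. Put $v=\zeta(u)$ if $Y$ is elliptic, and $v=0$ otherwise. The forms $du,dv$ are defined over $K_0$ and span $H^1_{\rm dR}(Y)$. The eigenvalues of $\sigma$ on this space are $\lambda$ and, in the elliptic case, $\bar\lambda$. Thus $\sigma v\in\bar\lambda v+\mathbb Cu+K_0$.

If $R$ is not integrable, put $K_0=\mathbb C(z)$ and $u=v=0$. In all cases define

$$S=k[u,v],\qquad F=\mathcal P(u).$$

The nonzero elements among $u,v$ are algebraically independent over $k$ (for the elliptic case see [SHR, §2]). The ring $S$ is closed under differentiation, its differential constants are $\mathbb C$, and $\sigma$ is an automorphism of it. Replacing $R$ by an iterate does not change $K_0$, $S$, $F$ or $T$.

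**Lemma 5.** *Let $R$ be integrable. The eigenvectors of $\sigma$ in $F$ are the constant multiples of $u^r$, with $r\in\mathbb Q$ if 0 is repelling and $r\in\mathbb Z$ otherwise. In particular $F^\sigma=\mathbb C$. The equation $\sigma\ell=\ell+1$ has no solution in $F$.*

*Proof.* In the repelling case, $F$ is the field of Puiseux series in $u$, and $\sigma$ multiplies $u^r$ by a constant of modulus $|\lambda|^r$. Compare coefficients.

In the other case, expand in $\mathcal P((u))$. On $\mathcal P$, the map $\sigma$ multiplies valuations by $d$. So an eigenvector in $\mathcal P$ has valuation 0 and eigenvalue 1, and is constant. Also, for $\ell\in\mathcal P$, the series $\sigma\ell-\ell$ never has valuation 0. ∎

## 3. Differential modules invariant under $R$

Let $K_0\subset L\subset k$ be a field with $\sigma L\subset L$. An *invariant module* over $L$ is a finite-dimensional differential module $(N,\nabla)$ with a $\sigma$-semilinear map $\Phi:N\to N$ whose image spans $N$ and which satisfies

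$$\nabla\Phi=R'\,\Phi\nabla.$$

Giving $\Phi$ amounts to giving an isomorphism between $N$ and its pullback by $\sigma$. A differential module is *unipotent* if it is an iterated extension of trivial modules. It is *trivial over $S$* if $S\otimes N$ has a basis of horizontal vectors.

**Theorem 6.** *Every invariant module over $k$ is trivial over $S$.*

This is an analogue, for all $R$, of the consistency theorems of [SS, SHR]. Call $L$ *stable* if it is finite over $K_0$ and $\sigma L\subset L$.

**Lemma 7.** *An invariant module $N$ over a stable field $L$ is unipotent over $k$ and trivial over $S$.*

*Proof.* Write $L=\mathbb C(X)$, with $X$ a smooth projective curve of genus $g$. Then $\sigma$ induces a map $\phi:X\to X$ of degree $d$, and $\phi^*N\simeq N$. Let $e_x$ be its local degree at $x$. The irregularities satisfy $\operatorname{Irr}_x(N)=e_x\operatorname{Irr}_{\phi(x)}(N)$. Their sum therefore equals $d$ times itself, so $N$ is regular singular.

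Let $\nu(x)\in\{1,2,\dots,\infty\}$ be the order of the local monodromy at $x$. Then $\nu(x)=\infty$ if and only if $\nu(\phi x)=\infty$. Otherwise

$$\nu(\phi x)=\nu(x)\gcd(e_x,\nu(\phi x)). \tag{2}$$

This is the relation defining Pakovich's generalized Lattès maps [Pa].

*Suppose $R$ is not integrable.* Let $\chi=2-2g-\sum_x(1-1/\nu(x))$. Riemann–Hurwitz gives

$$(d-1)\chi=\sum_x\Big(\frac{e_x}{\nu(\phi x)}-\frac1{\nu(x)}\Big),$$

and each summand is nonnegative by (2).

If $\chi=0$, then $\phi$ is a self-covering of the Euclidean orbifold $(X,\nu)$. It lifts to an affine map of $\mathbb C$. This map descends to $\mathbb C/\Lambda$, where $\Lambda$ is the translation lattice of the orbifold group. The composite $\mathbb C/\Lambda\to X\to\mathbb P^1$ then shows that $R$ is integrable, a contradiction.

So $\chi>0$, and the orbifold fundamental group is finite. Thus $N$ is regular singular with finite monodromy, and is trivial over $k$.

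*Suppose $R$ is integrable.* Let $X^\circ$ be the preimage of $Y$. If $Y$ is elliptic, then $g=1$, because $X$ has a self-map of degree $d\geq 2$. If $Y=\mathbb G_m$, then $X\setminus X^\circ$ is a finite completely invariant set with at least two points. The map $\phi$ is totally ramified at each of them. Riemann–Hurwitz then gives $X^\circ\simeq\mathbb G_m$.

In both cases $X^\circ\to Y$ is unramified. Hence $X^\circ=\mathbb C/\Lambda$, and $\phi$ is affine with multiplier $\lambda$. By (2), the finite set $\{x\in X^\circ:\nu(x)>1\}$ is its own preimage under an unramified map of degree $d$. So it is empty.

The monodromy is therefore a representation of $\Lambda$. Its finitely many eigencharacters are permuted by composition with $\lambda$. So it is unipotent on the finite-index subgroup $\Lambda'=(\lambda^r-1)\Lambda$, for some $r\ge1$.

Every homomorphism $\Lambda'\to\mathbb C$ is the period map of a linear combination of $du,dv$; in the elliptic case this is Legendre's relation. Hence on $\mathbb C/\Lambda'$ a fundamental matrix $Z$ has the same monodromy as $P=\exp(un_1+vn_2)$, for some commuting nilpotent constant matrices $n_1,n_2$. The matrix $ZP^{-1}$ is single-valued with moderate growth, so its entries are algebraic functions. Both assertions follow. ∎

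Put $\Gamma=\operatorname{Gal}(k/K_0)$. Then $\sigma^{-1}\Gamma\sigma\subset\Gamma$. The identity $\tau\sigma=\sigma(\sigma^{-1}\tau\sigma)$ shows:

> $(*)$ If $\Gamma_1\subset\Gamma$ is an open subgroup with $\sigma^{-1}\Gamma_1\sigma\subset\Gamma_1$, then its fixed field is stable.

*Proof of Theorem 6.*

**Step 1. An invariant module $M$ over $k$ that is simple as a differential module is trivial.**

Let $\Gamma_1$ consist of those $\tau\in\Gamma$ for which some $\tau$-semilinear bijection $t_\tau$ of $M$ commutes with $\nabla$. This subgroup is open, because $(M,\nabla)$ is defined over a finite extension of $K_0$. The map $\Phi^{-1}t_\tau\Phi$ is $\sigma^{-1}\tau\sigma$-semilinear. It commutes with $\nabla$ because $\tau$ fixes $R'$. By $(*)$, the fixed field $L$ of $\Gamma_1$ is stable.

By Schur's lemma, $t_\tau$ is unique up to a factor in $\mathbb C^\times$. So conjugation by $t_\tau$ defines a continuous semilinear action of $\Gamma_1$ on $\operatorname{End}_kM$. By Galois descent, its invariants are an $L$-form of $\operatorname{End}_kM$. This form is preserved by the connection and by $B\mapsto\Phi B\Phi^{-1}$.

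By Lemma 7, $\operatorname{End}_kM$ is unipotent. It is also semisimple, being a tensor product of simple modules in characteristic zero. So it is trivial, and Schur's lemma gives $\dim M=1$.

Now $M$ is described by the class of a form $\beta$ in the $\mathbb Q$-vector space $k\,dz/d\log k^\times$. This class is fixed by $\sigma$, so its stabilizer in $\Gamma$ satisfies $(*)$. Averaging over the stabilizer, we may assume $\beta\in L\,dz$ with $L$ stable.

Write $\sigma\beta-\beta=d\log a$. Taking the trace from $L(a)$ to $L$ gives $m(\sigma\beta-\beta)\in d\log L^\times$ for some $m\ge1$. Thus $m\beta$ defines an invariant module of rank one over $L$. By Lemma 7 the class of $m\beta$ is zero, and hence so is that of $\beta$.

**Step 2. Every invariant module over $k$ is unipotent.**

Pullback by $\sigma$ is an autoequivalence of the category of differential modules over $k$. It permutes the composition factors of an invariant module. Each factor is therefore invariant for an iterate of $R$, and Step 1 applies.

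**Step 3. The map $\sigma$ has no eigenvector in $\mathbf H=S\,dz/dS$.**

Let $\Gamma$ act on $S$, fixing $u$ and $v$. This action commutes with differentiation. The identity $\tau\sigma=\sigma(\sigma^{-1}\tau\sigma)$ holds on $S$, since $\sigma$ preserves $K_0[u,v]$.

Suppose $\sigma\alpha-\mu\alpha=ds$, with $\alpha\in S\,dz$ and $s\in S$. We may assume $\mu\neq0$, as $\sigma$ is bijective on $\mathbf H$. The stabilizer of $[\alpha]$ satisfies $(*)$. By averaging, we may take first $\alpha$ and then $s$ to have coefficients in a stable field $L$.

Let $N_0\subset L[u,v]$ consist of the polynomials of degree at most $n$, with $n$ large. Put $N=N_0\oplus Ly$, with $\nabla y=\alpha/dz$ and $\Phi y=\mu y+s$. This is an invariant module. By Lemma 7, $S\otimes N$ contains a horizontal vector with nonzero $y$-coefficient. That coefficient is constant, so we may take the vector to be $y+n_0$, with $n_0\in S\otimes N_0$. The image of $n_0$ under the multiplication map $S\otimes N_0\to S$ is a primitive of $-\alpha$. So $[\alpha]=0$.

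**Step 4. Induction on the dimension.**

Let $M\neq0$ be invariant. By Step 2, the finite-dimensional $\mathbb C$-space of horizontal linear forms $\pi:M\to k$ is nonzero. Choose an eigenvector of $\pi\mapsto\sigma\pi\Phi^{-1}$. Its kernel $M_1$ is an invariant module. By induction $S\otimes M_1=S\otimes_{\mathbb C}V$, where $V$ is the $\Phi$-stable space of horizontal vectors.

Choose $m\in M$ with $\pi(m)=1$. Then $\nabla m\in M_1$, and $\Phi m-\mu m\in M_1$ for some $\mu\in\mathbb C^\times$. So $\Phi\otimes\sigma$ multiplies the class of $\nabla m\,dz$ in $V\otimes\mathbf H$ by $\mu$. The components of this class span a finite-dimensional $\sigma$-stable subspace of $\mathbf H$, which is zero by Step 3. Hence $m$ can be corrected by an element of $S\otimes M_1$ to a horizontal vector. ∎

**Lemma 8.** *Let $R$ be integrable, $\beta\in k\,dz$ and $0<|\mu|<1$. If $\sigma\beta-\mu\beta\in dk$, then $\beta\in dk$.*

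*Proof.* By Step 3, $\beta=ds$ with $s\in S$. The partial derivatives in the variables of the polynomial ring $S$ commute with $d/dz$. So the partial derivatives of $s$ are constants, and $s\in k+\mathbb Cu+\mathbb Cv$. The class of $\beta$ modulo $dk$ thus lies in the image of $H^1_{\rm dR}(Y)$. There all eigenvalues of $\sigma$ have modulus greater than 1. ∎

## 4. Projective isomonodromy

A *Picard–Vessiot field* is a difference field $Q=k(U)$ with $Q^\sigma=\mathbb C$, where $U$ is an invertible matrix satisfying $\sigma U=AU$ and $A\in GL_n(k)$. Let $G$ be its group of $k$-automorphisms commuting with $\sigma$. We use these standard facts of difference Galois theory (see [PS, Chapter 1] and [ADH, §2.1]), in the form they take over the algebraically closed field $k$.

* **(P1)** $G$ is a connected linear algebraic group over $\mathbb C$, and $Q^G=k$. The ring $E=k[U,1/\det U]$ is the set of $\sigma$-finite elements of $Q$. As a $k$-algebra with $G$-action, $E\simeq k\otimes\mathbb C[G]$, with $G$ acting by right translation.
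* **(P2)** $\mathfrak g=\operatorname{Lie}G$ is the algebra of $k$-derivations of $Q$ commuting with $\sigma$. Their common kernel is $k$.
* **(P3)** An intermediate difference field stable under $G$ is again a Picard–Vessiot field.

Fix a Levi decomposition $G=H\ltimes G_u$, and put $\mathfrak n=\operatorname{Lie}G_u$. All derivations below are $\mathbb C$-linear. A derivation $D$ with $Dk\subset k$ and $D\sigma=a\sigma D$, where $a\in k^\times$, preserves $\sigma$-finiteness. Hence it preserves $E$.

The next lemma is in the spirit of Buium's splitting criterion for algebraic groups with a derivation [Bu].

**Lemma 9.** *Let $D$ be a derivation of $Q$ that preserves $k$ and $E$ and commutes with $H$. Suppose $[D,\mathfrak n]\subset w\mathfrak n$ for some $w\in E$ killed by $\mathfrak n$. Then $E$ is a union of finite-dimensional $k$-subspaces stable under $\sigma$ and $D$.*

*Proof.* Let $E_j$ consist of the elements killed by all products of $j$ elements of $\mathfrak n$. These subspaces exhaust $E$. They are stable under $\sigma$, under $H$ and under multiplication by $w$. The formula $\xi De=D\xi e-[D,\xi]e$ shows by induction that $DE_j\subset E_j$.

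By (P1), $E_j\simeq k\otimes\mathbb C[H]\otimes V_j$, where $V_j\subset\mathbb C[G_u]$ is a finite-dimensional $H$-module. So the $H$-isotypic components of $E_j$ are finite-dimensional over $k$. Both $\sigma$ and $D$ preserve them. ∎

**Proposition 10.** *Let $k\subset L\subset Q$ be a field with $\sigma L=L$. Suppose that $L$ has a derivation $a\mapsto a'$ extending $d/dz$, with $(\sigma a)'=R'\sigma(a')$. Suppose also that the fields $gL$, for $g\in G$, generate $Q$.*

*Then $d/dz$ extends from $k$ to a derivation $\nabla$ of $Q$ such that $(E,\nabla,\sigma)$ is a union of invariant modules. If $R$ is not integrable, $\nabla$ can be chosen to extend the derivation of $L$.*

*Proof.* Let $\Omega=\Omega_{Q/\mathbb C}$, and let $I$ be the $Q$-span of the $\sigma$-invariant forms in $\Omega$. For $a\in L$ put $\theta(a)=da-a'dz$. Since $\sigma\theta(a)=\theta(\sigma a)$, the $Q$-span $J$ of these forms is $\sigma$-stable.

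Any extension to $Q$ of the derivation of $L$ annihilates $J$ but not $dz$. So $J$ embeds in $\Omega_{Q/k}=\Omega/Q\,dz$. The latter space is spanned by invariant vectors, namely the entries of $U^{-1}dU$. Each of its $\sigma$-stable subspaces is then spanned by invariant vectors: take the reduced echelon basis relative to an invariant basis. Hence $J\subset I$. Since $I$ is $G$-stable and the $gL$ generate $Q$, we obtain

$$\Omega=I+Q\,dz.$$

Suppose first that $dz\notin I$. Define $\nabla$ by $da\equiv(\nabla a)\,dz\pmod I$. This derivation extends that of $L$, commutes with $G$, and satisfies $\nabla\sigma=R'\sigma\nabla$. Lemma 9 completes the proof in this case.

From now on suppose $I=\Omega$. Let $\hat{\mathfrak g}$ be the Lie algebra of all derivations of $Q$ commuting with $\sigma$. It contains the basis dual to an invariant basis of $\Omega$, so one of its elements does not kill $z$. Every $\delta\in\hat{\mathfrak g}$ satisfies $\sigma(\delta z)=R'\delta z$, so the values $\delta z$ are proportional over $\mathbb C$. Thus $\mathfrak g$ has codimension one in $\hat{\mathfrak g}$.

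**Step 1. $R$ is integrable.** (Compare Casale [Ca].)

We use Lie's classification of transitive Lie algebras on a line. It gives a surjection of $\hat{\mathfrak g}$ onto one of

$$\langle\partial_t\rangle,\qquad\langle\partial_t,t\partial_t\rangle,\qquad\langle\partial_t,t\partial_t,t^2\partial_t\rangle,$$

under which $\mathfrak g$ is the preimage of the vector fields vanishing at 0. Let $\delta$ lift $\partial_t$, and put $z_j=\delta^jz$. The kernel is an ideal that kills $z$, so by induction it kills every $z_j$.

Let $\xi_1,\xi_2$ be lifts of $t\partial_t,t^2\partial_t$, when these occur. Modulo the kernel, $[\delta,\xi_1]=\delta$ and $[\delta,\xi_2]=2\xi_1$. Hence

$$\xi_1z_j=-jz_j,\qquad \xi_2z_1=0,\quad \xi_2z_2=2z_1,\quad \xi_2z_3=6z_2.$$

It follows that $\mathfrak g$ kills $q=\tfrac32z_2^2/z_1^4-z_3/z_1^3$. So $q\in k$. Now $-qz_1^2$ is the Schwarzian derivative of $z$ with respect to $\delta$. Write $\{\cdot\}$ for the Schwarzian with respect to $z$. The chain rule applied to $\sigma z=R(z)$ gives

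$$R'^2\sigma q+\{R\}=q. \tag{3}$$

Consider the differential module with basis $e,\nabla e$ and $\nabla^2e=-qe/2$. By (3), it is invariant, with $\Phi e=\sqrt{R'}\,e$ and $\Phi\nabla e=(R')^{-1}\nabla\Phi e$.

If $R$ were not integrable, Theorem 6 would give two independent solutions of $y''+qy/2=0$ in $k$. Their ratio $h$ satisfies $\{h\}=q$, and (3) gives $\{\sigma h\}=q$. So $\sigma h$ is a Möbius transform of $h$, contrary to Lemma 4(b).

**Step 2. Choice of a derivation.**

Put $w=1/(u'\,\delta z)$. Then $\sigma w=\lambda^{-1}w$. So $w\in E$, the group $G$ acts on $w$ by a character, and $\mathfrak nw=0$. By Lemma 4(b), $w\notin k$.

Consider the derivations $D$ of $Q$ that restrict to $d/du=(u')^{-1}d/dz$ on $k$ and satisfy

$$D\sigma=\lambda\sigma D.$$

They form the affine space $w\delta+w\mathfrak g$, on which $G$ acts by conjugation. The map $D\mapsto(DU)U^{-1}$ embeds this space equivariantly and affinely in the rational $G$-module $M_n(E)$. Since $H$ is reductive, it has a fixed point in this affine space. Fix such a $D$.

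For $\xi\in\mathfrak g$, the derivation

$$c(\xi)=w^{-1}[D,\xi]$$

kills $k$ and commutes with $\sigma$. So it belongs to $\mathfrak g$. By Lemma 9, it suffices to prove $c(\mathfrak n)\subset\mathfrak n$; we can then take $\nabla=u'D$.

**Step 3. The obstruction is scalar.**

Let $\mathfrak g_0\supset\mathfrak n$ be the ideal of elements of $\mathfrak g$ that kill $w$. Since $\sigma(Dw)=\lambda^{-2}Dw$, we have $Dw\in\mathbb Cw^2$. Hence $c(\mathfrak g_0)\subset\mathfrak g_0$. By the Jacobi identity, $c$ is a derivation of the Lie algebra $\mathfrak g_0$. In characteristic zero, derivations preserve the radical. Therefore

$$c(\mathfrak n)\subset\operatorname{rad}\mathfrak g_0\subset\operatorname{rad}\mathfrak g=\mathfrak n\oplus\operatorname{Lie}Z(H).$$

By Schur's lemma, $c(\mathfrak n)$ thus acts by scalars on each irreducible representation of $G$. This is the projective isomonodromy. The differentials of the characters of $G$ separate the points of $\operatorname{Lie}Z(H)$. So it remains to show that they vanish on $c(\mathfrak n)$.

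**Step 4. If $y\in Q^\times$ and $a=\sigma y/y\in k$, then $Dy/y\in k+\mathbb Cw$.**

For $j\ge1$ put $\eta_j=D^{j-1}(Dy/y)$ and $b_j=D^{j-1}(Da/a)\in k$. Then $\eta_j$ solves

$$\lambda^j\sigma r-r=b_j. \tag{$4_j$}$$

The solutions in $Q$ of the homogeneous equation form the line $\mathbb Cw^j$. Thus, for any solution $r$ and any $\xi\in\mathfrak g$, we have $\xi r=\kappa(\xi)w^j$, where $\kappa$ is a linear form on $\mathfrak g$.

Since $w\notin k$, some $\xi_0\in\mathfrak g$ satisfies $\xi_0w=w$. Choose $j\geq1$ that is not an eigenvalue of $\operatorname{ad}\xi_0$. Subtract a multiple of $w^j$ from $\eta_j$ to obtain a solution $r$ with $\xi_0r=0$. Then $\kappa([\xi_0,\xi])=j\kappa(\xi)$ for every $\xi$. So $\kappa=0$, and $r\in k$.

Suppose $j\ge2$ and $r\in k$ solves $(4_j)$. Then

$$\sigma(r\omega)-\lambda^{1-j}r\omega=\lambda^{1-j}\,db_{j-1}.$$

By Lemma 8, $r=Dr_1$ with $r_1\in k$. The element $\lambda^{j-1}\sigma r_1-r_1-b_{j-1}$ of $k$ has derivative zero, so it is constant. Since $\lambda^{j-1}\ne1$, adding a constant to $r_1$ gives a solution of $(4_{j-1})$.

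By descending induction, $(4_1)$ has a solution in $k$. It differs from $\eta_1$ by an element of $\mathbb Cw$.

**Step 5. The scalars vanish.**

Let $\psi$ be a character of $G$. By (P1), there is $y\in E\setminus\{0\}$ with $gy=\psi(g)y$ for all $g\in G$. Then $\sigma y/y\in Q^G=k$. An element $\xi\in\mathfrak n$ kills $k$, $w$ and $y$. By Step 4 it also kills $Dy$. Hence

$$0=[D,\xi]y=w\,d\psi(c(\xi))\,y.$$

So $d\psi(c(\xi))=0$, as required. ∎

## 5. Proofs of the main results

We need one more descent lemma.

**Lemma 11.** *Let $R$ be integrable, and let $\hat F\supset F$ be a difference field with $\hat F^\sigma=\mathbb C$. Let $W\subset\hat F$ be the ring of elements killed by a nonzero polynomial in $\mathbb C[\sigma]$. Let $W_0$ be the $\mathbb C$-span of the eigenvectors of $\sigma$ in $F$. Then*

$$F\cap S[W]=S[W_0],\qquad F\cap\operatorname{Frac}S[W]=\operatorname{Frac}S[W_0].$$

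*Proof.* If $\sigma\ell=\ell+1$ has a solution in $\hat F$, fix one. Otherwise omit $\ell$ in what follows.

The element $\ell$ is transcendental over $F$. Indeed, a minimal polynomial $X^n+aX^{n-1}+\cdots$ would give the solution $-a/n\in F$, contrary to Lemma 5. Comparing leading coefficients shows that $\sigma$ has the same group of eigenvalues on $F(\ell)$ as on $F$.

Choose eigenvectors $e_i\in\hat F$, including 1, whose eigenvalues represent the cosets of this group among the eigenvalues on $\hat F$. They are linearly independent over $F(\ell)$. To see this, normalize one coefficient of a shortest relation to 1 and apply $\sigma$. Each other coefficient would be an eigenvector whose eigenvalue is a ratio of two distinct representatives.

Every generalized eigenvector is an eigenvector times an element of $\mathbb C[\ell]$. So the elements $e_i\ell^j$ span $S[W]$ over $S[W_0]$. They are linearly independent over $F$. Both equalities follow by comparing coefficients. ∎

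*Proof of Theorem 1.* The formulas of §2 show that $T\subset\mathcal A\cap\mathcal D$.

**Reduction to Proposition 10.** Let $f\in\mathcal M\cap\mathcal D$. The field $k(\sigma^if:i\in\mathbb Z)$ lies in a finitely generated extension of $k$, so it is finitely generated over $k$. Its elements are differentially algebraic. Hence the differential field $L\subset\mathcal M$ that it generates is also finitely generated as a field over $k$. Moreover $\sigma L=L$.

Choose a finite-dimensional $\sigma$-stable $k$-subspace $M\subset\mathcal A$ with $L\subset k(M)$. A basis of $M$ is a solution vector of a system $\sigma U=AU$ with $A\in GL_n(k)$.

The Picard–Vessiot ring of this system over $F$ is a finite product of domains, cyclically permuted by $\sigma$ [PS, Corollary 1.16]. By Lemmas 4 and 5, every positive power of $\sigma$ has fixed field $\mathbb C$ in $F$. Replace $R$ by an iterate and take the fraction field of one factor. We obtain a difference field $\hat F\supset F$, with $\hat F^\sigma=\mathbb C$, that contains a fundamental matrix $U$.

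Now $k(U)$ is a Picard–Vessiot field containing $M$, and hence $L$. Let $Q$ be the compositum of the Galois conjugates of $L$. By (P3), Proposition 10 applies to $Q$. Let $E$ and $\nabla$ be as in that proposition. If $f\in\mathcal A$, then $f\in E$.

**The non-integrable case.** Here $S=k$. By Theorem 6, $Q$ is generated over $k$ by its field $C_1$ of $\nabla$-constants. On $L$, the derivation $\nabla$ is $d/dz$, whose constants are $\mathbb C$. By the Wronskian criterion, $L$ and $C_1$ are linearly disjoint over $\mathbb C$.

Write $f=\sum p_ic_i/\sum q_ic_i$, with $p_i,q_i\in k$ and with $c_i\in C_1$ linearly independent over $\mathbb C$. Then $fq_i=p_i$ for all $i$. So $f\in k$.

**The integrable case.** Let $N\subset E$ be an invariant module. By Theorem 6, $S\otimes N=S\otimes_{\mathbb C}V$, with $V$ finite-dimensional and $\sigma$-stable. The multiplication map $S\otimes N\to\hat F$ commutes with $\sigma$, so it sends $V$ into $W$. Hence $E\subset S[W]$.

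By Lemma 11, $f\in\operatorname{Frac}S[W_0]$, and $f\in S[W_0]$ if $f\in\mathcal A$. If 0 is repelling, Lemma 5 gives $S[W_0]=T$. Otherwise it gives $f\in k(u)\cap\mathcal P=k$. This proves both equalities of the theorem.

**Linear disjointness.** We use the standard device of taking independent copies. Let $g_0,\dots,g_n\in\mathcal D$, with $g_1,\dots,g_n$ linearly independent over $\mathcal M$. Suppose $g_0=\sum_{i\geq1}f_ig_i$ with $f_i\in\mathcal M$. It suffices to show that each $f_i$ lies in $\mathcal D$.

The $n$-fold tensor power of $\mathcal P$ over $\mathcal M$ is a reduced differential ring. Let $g_{ij}$ be the copy of $g_i$ in the $j$th factor. By linear independence, $\det(g_{ij})_{1\le i,j\le n}\neq0$. Choose a minimal prime ideal not containing this determinant. In characteristic zero, it is a differential ideal.

In the fraction field of the quotient, Cramer's rule expresses each $f_i$ rationally in the $g_{lj}$, for $0\le l\le n$ and $1\le j\le n$. These elements are differentially algebraic over $\mathbb C(z)$. Hence so is $f_i$. ∎

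Corollary 2 is the case $T=k$ of Theorem 1.

*Proof of Corollary 3.* An integrable map has at most four critical values [Mi], so $R$ is not integrable. A solution $f\in\mathcal D$ is therefore algebraic.

Put $K=\mathbb C(z)$ and $L=K(f,\sigma f,\dots)$. By (1), $L$ is stable. Since $a_0\ne0$, it is generated by $K$ and $\sigma L$. So $(L,d/dz,\sigma)$ is an invariant module over $K$.

Its local monodromy is nontrivial exactly on the branch set $\Sigma$ of $L/K$. By (2), every unramified $R$-preimage of a point of $\Sigma$ lies in $\Sigma$. Each point has at least $d-2$ unramified preimages, so $(d-2)|\Sigma|\le|\Sigma|$. As $d\geq4$, the set $\Sigma$ is empty. Thus $L=K$. ∎
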